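\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathscr O}
\newcommand{\T}{\mathscr T}
\newcommand{\G}{\mathscr G}
\newcommand{\M}{\overline M}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\title[The multiple cover formula for general curves]{The multiple cover formula for general curves in Calabi--Yau threefolds}
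\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gromov--Witten invariants, stable pairs, multiple covers.}
\subjclass[2020]{Primary 14N35; Secondary 14J32, 32G10.}

\begin{document}

\begin{abstract}
We prove that all multiples of a smooth curve with very general Calabi--Yau neighbourhood are isolated, and that their contribution to curve counting depends only on the genus. The contribution of any isolated cycle in any Calabi--Yau threefold, however singular or non-reduced, is a combination of these universal series with nonnegative integer coefficients. So Gromov--Witten invariants bound the actual number of curves whenever that number is finite. In every genus $g\geq 3$ the universal series differs from the local curve series of Bryan and Pandharipande. We compute the first correction, and the whole correction in degree three for $g=3,4$.
\end{abstract}

\maketitle

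\tableofcontents

\section{Introduction}

Let $C$ be a smooth curve of genus $g$ in a Calabi--Yau threefold $Y$, with normal bundle $N$. Its contribution to the curve counts in the class $[C]$ is well understood. For projective $Y$, the local stable pair series is
\begin{equation}\label{eq:degone}
\PT_C(q)=n_{g,C}\cdot q^{1-g}(1+q)^{2g-2}
\end{equation}
for an integer $n_{g,C}$ \cite{PT}. Ricolfi \cite{Ric} showed that the local Donaldson--Thomas series differs from it by the MacMahon factor, and Oberdieck \cite{Ob} proved this for Cohen--Macaulay curves.

To pass from virtual counts to actual curves one also needs the contribution of $C$ to the classes $d[C]$. In genus $0$ and $1$ this is given by the multiple cover formulas of \cite{AM,FP,Pan}. For higher genus, Bryan and Pandharipande \cite{BP1} introduced the \emph{idealized} contributions
\begin{equation}\label{eq:ideal}
I_{h,d}(g)=\int_{[\M_h(C,d)]^{\vir}}c(-R\pi_\ast f^\ast N),
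\end{equation}
and computed them in \cite{BP3}. These are the true contributions if $H^0(f^\ast N)=0$ for all the covers $f$ involved. For general $N$ this rigidity holds in degree $2$. But for $g=3$ it fails in degree $3$ for every $N$, and the numbers \eqref{eq:ideal} then violate the expected integrality \cite{BP2}. This leaves open whether a general curve of higher genus has a well defined contribution in all degrees, and what it would be.

\subsection{Main result}
For a nonzero effective $1$-cycle $\gamma$, let $\M_h(Y,\gamma)\subset\M_h(Y)$ be the compact set of stable maps of genus $h$ with cycle $\gamma$. We call $\gamma$ \emph{$h$-isolated} if $\M_j(Y,\gamma/l)$ is open in $\M_j(Y)$ for all $j\leq h$ and all positive integers $l$ dividing $\gamma$. In that case we have the local invariant
\[
\GW_{h,\gamma}=\deg\,[\M_h(Y,\gamma)]^{\vir}\in\Q .
\]
A smooth curve $C\subset Y$ is called \emph{very general} if each finite jet of $Y$ along $C$ is generic among Calabi--Yau jets (Definition \ref{def:vg}). Such curves exist in every genus.

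\begin{theorem}\label{thm:main}
There are rational numbers $G_{h,d}(g)$, for $g,h\geq 0$ and $d\geq 1$, with the following properties.
\begin{enumerate}
\item If $C\subset Y$ is a very general curve of genus $g$, then $dC$ is $h$-isolated for all $d$ and $h$, and $\GW_{h,dC}=G_{h,d}(g)$.
\item If $\gamma$ is an $h$-isolated cycle in any Calabi--Yau threefold $Y$, then
\begin{equation}\label{eq:main}
\GW_{h,\gamma}=\sum_{d\mid\gamma}\ \sum_{g\leq h}e_{g,\gamma/d}\cdot G_{h,d}(g),
\end{equation}
where the $e_{g,\gamma/d}$ are nonnegative integers, independent of $h$.
\item In this formula $e_{g,\gamma}=0$ if $\M_g(Y,\gamma)$ is empty, and $e_{g,\gamma}\geq 1$ if $\gamma$ is an integral curve of geometric genus $g$.
\end{enumerate}
\end{theorem}

Since $G_{g,1}(g)=1$, the relations \eqref{eq:main} determine the numbers $e_{g,\gamma}$ recursively. The content of (2) is that they are nonnegative integers. They count the smooth curves into which $\gamma$ breaks up when its neighbourhood is deformed. By (1) these inequalities are optimal. We deduce a bound for the number of curves on a projective threefold (Corollary \ref{cor:bound}) and an extension of \eqref{eq:degone} to all multiples of an isolated curve (Corollary \ref{cor:pt}).

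The universal numbers are not the idealized ones.

\begin{theorem}\label{thm:three}
One has $G_{h,d}(g)=I_{h,d}(g)$ if $g\leq 1$, if $d\leq 2$, or if $(g,d)=(2,3)$. For $g\geq 3$,
\[
\sum_{h}\bigl(G_{h,3}(g)-I_{h,3}(g)\bigr)u^{2h-2}\equiv
\frac83\,9^{g-3}\binom g3\Bigl(2\sin\frac u2\Bigr)^{6g}\mod u^{6g+4}.
\]
For $g=3$ and $g=4$ the two sides are equal.
\end{theorem}

For $g=3$ the coefficient is $8/3$, which accounts for the failure of integrality observed in \cite{BP2}. In every degree we identify $G_{h,d}(g)-I_{h,d}(g)$ with a virtual count of $\C^\ast$-orbits of curves in $\Tot(N)$, in Proposition \ref{prop:master}. We do not evaluate this count outside the range of Theorem \ref{thm:three}, so we do not obtain a closed formula for all $G_{h,d}(g)$.

\medskip
The idea of breaking a curve into simple ones by deforming its neighbourhood was used by Bryan, Katz and Leung \cite{BKL} for contractible rational curves. For generic almost complex structures, Ionel and Parker \cite{IP} obtain an expansion with integer coefficients of either sign, and Wendl \cite{Wen} proves super-rigidity. The closest work is Pardon's \cite{Par}, from which we take the method of achieving transversality by regluing a complex manifold along a divisor. His geometric local curve elements record the contribution of a multiple of an unobstructed curve, but they depend on choices. We reglue in a way that preserves the volume form, and we prove transversality for all jets of the threefold along all curves at once. This is what makes the contributions universal.

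\medskip
\noindent\emph{Conventions.}
A Calabi--Yau threefold is a complex threefold with a holomorphic volume form $\Omega$. It need not be compact or algebraic. Curves are compact and reduced. Stable maps are nonconstant and have connected domain. As in \cite{Par}, the virtual class of \cite{BF} is used in the analytic category; see also \cite{Sie}. Its degree on compact open sets of stable maps is additive, is constant in proper families, and agrees with the algebraic degree when the data are algebraic. We also use Gromov compactness: stable maps of fixed genus and bounded area, with images in a fixed compact set, have convergent subsequences, also when the complex structure varies in a convergent sequence.

\section{The multiple cover formula}\label{sec:formula}

Here we define very general curves and reduce Theorem \ref{thm:main} to two statements, which are proved in Section \ref{sec:proofs}.

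\medskip
Let $C\subset Y$ be a smooth connected curve of genus $g$ with ideal $\mathscr I$, and let $C_k$ be the projective scheme defined by $\mathscr I^{k+1}$. Locally there are coordinates $z$ and $w=(x,y)$ such that
\[
C=\{w=0\},\qquad \Omega=dz\wedge dx\wedge dy.
\]
Indeed, if $\Omega=a\,dz\wedge dx\wedge dy$ one replaces $y$ by $\int_0^y a\,dy$. We give $z$ weight $0$ and $x,y$ weight $1$.

Let $\T$ be the sheaf of divergence-free vector fields on the formal neighbourhood of $C$. For $k\geq 0$ put
\[
\T^k=\{v\in\T\mid v(\OO)\subset\mathscr I^k,\ v(\mathscr I)\subset\mathscr I^{k+1}\}.
\]
In coordinates these are the fields of weight at least $k$. We have $\T/\T^0=N$, and exact sequences
\begin{equation}\label{eq:graded}
0\to\Sym^{k+2}N^\vee\otimes K_C\to\T^k/\T^{k+1}\to\Sym^kN^\vee\otimes T_C\to 0.
\end{equation}
The second map takes the $\partial_z$-component. The first sends a $1$-form $H=H(z,w)\,dz$ to the vertical field $v_H$ defined by $\iota_{v_H}\Omega=dH$.

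Let $\G$ be the sheaf of volume-preserving automorphisms of the formal neighbourhood of the zero section in $\Tot(\OO_C\oplus K_C)$ that restrict to the identity on $C$. It has normal subgroups $\G^k=\exp\T^k$ for $k\geq1$. By the local form above, the formal neighbourhood of $C$ in $Y$ is given by a $\G$-torsor. Its \emph{$k$-jet} is the curve $C$ together with the induced $\G/\G^{k+1}$-torsor. The $k$-jet is algebraic by \eqref{eq:graded} and GAGA, and it determines the scheme $C_k$. Let $J_k$ be the stack of $k$-jets along curves of genus $g$. It is defined over $\Q$.

\begin{lemma}\label{lem:stack}
The stack $J_k$ is algebraic, locally of finite type, smooth and geometrically irreducible. The first order deformations of a jet are given by $H^1(C,\T^0/\T^{k+1})$. Any two complex points lying over the generic point of $J_k$ are conjugate under $\Aut(\C)$.
\end{lemma}

\begin{proof}
The stack $J_0$ classifies curves $C$ with a rank two bundle $N$ and an isomorphism $\det N\cong K_C$. It is smooth and geometrically irreducible. By \eqref{eq:graded}, the group $\G/\G^{k+1}$ is obtained from $\G/\G^k$ by two extensions with vector bundles as kernels. On a curve a torsor always lifts through such an extension. The lifts form a torsor under the vector bundle stack attached to $R\Gamma(C,V)[1]$, where $V$ is the relevant bundle in \eqref{eq:graded}. So $J_k\to J_{k-1}$ is smooth and surjective with irreducible fibres, and the first claim follows by induction. The second is the usual description by \v Cech cocycles.

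For the last claim take an irreducible smooth chart $T\to J_k$ over $\Q$. A complex point over the generic point of $J_k$ is defined over a countable subfield of $\C$. It therefore lifts to a complex point over the generic point of $T$. Any two embeddings $\Q(T)\to\C$ are conjugate.
\end{proof}

\begin{definition}\label{def:vg}
A smooth connected curve $C\subset Y$ is \emph{very general} if, for every $k$, its $k$-jet lies over the generic point of the $\Q$-stack $J_k$.
\end{definition}

The first statement we need says that an isolated contribution is determined by a finite jet.

\begin{prop}\label{prop:finite}
Let $C\subset Y$ be a smooth curve such that $\M_h(Y,dC)$ is open in $\M_h(Y)$. There is an integer $m$ with the following property. If the $m$-jet of $C'\subset Y'$ is conjugate under $\Aut(\C)$ to that of $C\subset Y$, then $\M_h(Y',dC')$ is open in $\M_h(Y')$, and it has the same virtual degree.
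\end{prop}

The second says that a neighbourhood of any curve can be deformed so that all curves in it become very general. Recall that a subset of a Banach ball is \emph{residual} if it contains a countable intersection of dense open sets.

\begin{theorem}\label{thm:generic}
Let $C$ be any curve in a Calabi--Yau threefold $Y$. There are an open neighbourhood $U$ of $C$ and a holomorphic family of Calabi--Yau structures $U_s$ on it, parametrized by the unit ball $B$ of a separable Banach space and with $U_0=U$, such that the following holds for all $s$ in a residual set $R\subset B$. Every integral curve $\Sigma\subset U_s$ is smooth, satisfies $H^0(N_\Sigma)=H^1(N_\Sigma)=0$, and is very general. Distinct integral curves in $U_s$ are disjoint.
\end{theorem}

Assuming these two results, we can prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider a family as in Theorem \ref{thm:generic} and let $s\in R$. The integral curves of $U_s$ are smooth and rigid, so there are countably many. The integral of a smooth $2$-form over the cycle of a stable map is then a continuous function on $\M_h(U_s)$ with countably many values. So the cycle is constant on connected components. As the curves are disjoint, we get a decomposition into open and closed substacks
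\begin{equation}\label{eq:decomp}
\M_h(U_s)=\coprod_{\Sigma,\,d}\M_h(U_s,d\Sigma).
\end{equation}

(1) Take for $C$ the zero section of $\Tot(L\oplus K_CL^{-1})$, where $L$ is a general line bundle of degree $g-1$. Its normal bundle has no cohomology, so it deforms to $U_s$ for small $s$. For small $s\in R$ we obtain a very general curve of genus $g$, whose multiples are isolated by \eqref{eq:decomp}. Define $G_{h,d}(g)$ to be their invariants. By Lemma \ref{lem:stack} and Proposition \ref{prop:finite}, every very general curve of genus $g$ has isolated multiples with the same invariants. Clearly $G_{g,1}(g)=1$, and $G_{h,d}(g)=0$ for $h<g$.

(2) Apply Theorem \ref{thm:generic} to the support of $\gamma$. By Baire's theorem there is an $s\in B$ such that $s/n\in R$ for all $n\geq 1$. Consider the family $U_{ts}$ over the unit disc, and its relative spaces of stable maps. For $j\leq h$ and $l\mid\gamma$, the compact open set $\M_j(Y,\gamma/l)$ is the central fibre of an open substack $\mathcal W_{j,l}$ that is proper over a smaller disc. By Gromov compactness, a sequence of stable maps of genus $j$ over $t=1/n$ lies eventually in $\mathcal W_{j,l}$ if and only if the images stay in a compact set and the cycles converge to $\gamma/l$ as currents.

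We claim that the following holds for $n$ large. A stable map of genus $j\leq h$ and degree $d$ onto a curve $\Sigma\subset U_{s/n}$ of genus $g$ lies in $\mathcal W_{j,l}$ if and only if $dl\mid\gamma$ and the embedding of $\Sigma$ lies in $\mathcal W_{g,dl}$.

Otherwise there is a sequence of counterexamples $\Sigma_n$. We have $g\leq j$, and $d$ is bounded because the areas of curves in a compact set are bounded below. So we may assume $g,j,d,l$ constant. Now $d[\Sigma_n]\to\gamma/l$ if and only if $[\Sigma_n]\to\gamma/dl$, and in that case $\gamma/dl$ is an integral cycle by Gromov compactness. The criterion above gives a contradiction.

Fix a large $n$, and let $e_{g,\gamma/l}$ be the number of embedded smooth curves in the fibre of $\mathcal W_{g,l}$ over $1/n$. This number is finite, by compactness and \eqref{eq:decomp}. By the claim, the fibre of $\mathcal W_{j,l}$ is the disjoint union of the stacks $\M_j(U_{s/n},d\Sigma)$, where $\Sigma$ runs through the curves counted by the $e_{g,\gamma/dl}$. Each such $\Sigma$ is very general. Deformation invariance and (1) now give \eqref{eq:main} for all the pairs $(j,\gamma/l)$. These relations are unitriangular, so the numbers $e_{g,\gamma/l}$ do not depend on any choice.

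(3) If $\M_g(Y,\gamma)$ is empty, then so are the nearby fibres of $\mathcal W_{g,1}$. If $\gamma$ is an integral curve of geometric genus $g$, the central fibre of $\mathcal W_{g,1}$ is one point, the normalization. The stack $\mathcal W_{g,1}$ has virtual dimension $1$, hence dimension at least $1$ at this point. So the nearby fibres are nonempty, and consist of maps with smooth domain. By the claim these maps have degree one, so they are embeddings.
\end{proof}

Summing over the cycles in a homology class gives a global statement. For projective $Y$, define rational numbers $e_{g,\beta}$ by
\[
\GW_{h,\beta}(Y)=\sum_{d\beta'=\beta}\ \sum_{g\leq h}e_{g,\beta'}\cdot G_{h,d}(g).
\]

\begin{corollary}\label{cor:bound}
Let $Y$ be a projective Calabi--Yau threefold with finitely many integral curves of geometric genus at most $h$ and degree at most $D$. For $g\leq h$ and $\deg\beta\leq D$, the number $e_{g,\beta}$ is an integer, and it is at least the number of integral curves of geometric genus $g$ in the class $\beta$.
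\end{corollary}

\begin{proof}
Stable maps of genus at most $h$ and degree at most $D$ have only finitely many cycles. So every cycle of degree at most $D$ is $h$-isolated, and $e_{g,\beta}=\sum_{[\gamma]=\beta}e_{g,\gamma}$.
\end{proof}

Nothing is assumed here about singularities, normal bundles or intersections of the curves. Finiteness cannot be dropped, since a smooth family of rational curves parametrized by $\mathbb P^1$ contributes $-2$. In terms of Gopakumar--Vafa invariants, the formulas of \cite{FP,Pan} give
\[
e_{0,\beta}=n_{0,\beta},\qquad
e_{1,\beta}=\sum_{d\beta'=\beta}\mu(d)\,n_{1,\beta'},\qquad
e_{2,\beta}=\sum_{d\beta'=\beta}d\,n_{2,\beta'}.
\]

To pass to stable pairs, set $-q=e^{iu}$ and
\[
\mathsf P_g(q,Q)=\exp\sum_{h,d}G_{h,d}(g)\,u^{2h-2}Q^d=1+q^{1-g}(1+q)^{2g-2}Q+\cdots.
\]
Write $\PT_\gamma(q)$ for the Behrend weighted series of stable pairs with cycle $\gamma$.

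\begin{corollary}\label{cor:pt}
The coefficients of $\mathsf P_g$ are rational functions of $q$ with Laurent expansions in $\Z(\!(q)\!)$. Let $C$ be a curve in a projective Calabi--Yau threefold such that every cycle $\gamma$ supported on $C$ is an isolated point of the Chow variety. Then, after expansion in $u$,
\[
1+\sum_{\gamma}\PT_\gamma(q)\,Q^\gamma=\prod_{\gamma}\prod_{g\geq0}\mathsf P_g(q,Q^\gamma)^{e_{g,\gamma}},\qquad e_{g,\gamma}\in\Z_{\geq0}.
\]
\end{corollary}

\begin{proof}
By \cite[Thm.~1.7]{Par}, the stable pair series of an isolated point of the cycle space is rational, and equals its disconnected Gromov--Witten series. For $s\in R$ the cycle space of $U_s$ is a countable analytic space, hence discrete. This gives the first claim. For the second, the virtual and the weighted counts of stable pairs agree by \cite{Beh}, and one exponentiates \eqref{eq:main}.
\end{proof}

If $C$ is smooth of genus $g$, the coefficient of $Q^C$ is \eqref{eq:degone}, and $e_{g,C}=n_{g,C}$.

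\section{Proofs}\label{sec:proofs}

\subsection{Finite determinacy}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Let $M_k=\M_h(C_k,d)$ be the algebraic stack of stable maps to $C_k$. Near $\M_h(Y,dC)$ it is a closed substack of $\M_h(Y)$, with ideal $\mathfrak a_k$. On the universal curve let $\mathscr J$ be the ideal generated by the pullback of $\mathscr I$. Then $\mathfrak a_k$ is the smallest ideal with $\mathscr J^{k+1}\subset\mathfrak a_k\OO$. Since $\mathscr J^{k+2}\subset\mathfrak a_0\mathfrak a_k\OO$, we get
\begin{equation}\label{eq:nak}
\mathfrak a_{k+1}\subset\mathfrak a_0\mathfrak a_k .
\end{equation}
By assumption $\mathfrak a_0$ is nilpotent near the compact set $M_0$. So $\mathfrak a_k=0$ there for some $k$, and $M_k=M_{k+1}$ is the open substack $\M_h(Y,dC)$.

Put $m=2k+1$. The equality $M_k=M_{k+1}$ only involves $C_{k+1}$, so it also holds for $C'\subset Y'$. By \eqref{eq:nak} and Nakayama's lemma, $\mathfrak a'_k=0$ near $M'_0$. Thus $M'_k$ is open in $\M_h(Y')$.

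The universal map factors through $C_k$. So the obstruction theory is obtained, by algebraic operations, from the map of $\Omega^1_Y|_{C_k}$ to the truncated cotangent complex
\[
\bigl[\mathscr I^{k+1}/\mathscr I^{2k+2}\to\Omega^1_Y|_{C_k}\bigr]
\]
of $C_k$. This map is determined by $C_m$. The degree of an algebraic virtual class is invariant under $\Aut(\C)$.
\end{proof}

\subsection{Regluing with a volume form}\label{sec:reglue}
We construct the family in Theorem \ref{thm:generic}. The construction is a volume-preserving version of the one in \cite[\S5]{Par}.

On each component of $C$ choose a smooth point of $C$, and coordinates $(z,w)$ around it as in Section \ref{sec:formula}. After rescaling, the charts contain disjoint closed boxes $\{|z|\leq3,\ |w|\leq\delta_0\}$. If we remove the discs $|z|\leq1$ from $C$, no compact component remains. By Siu's theorem \cite{Siu}, what is left has a Stein neighbourhood $V$. Choose $\delta<\delta_0$ so that each set $\{2\leq|z|\leq3,\ |w|\leq\delta\}$ lies in $V$, and put
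\[
P_i=\{|z|<3,\ |w|<\delta\},\qquad K_i=\{|z|\leq3,\ \delta\leq|w|\leq\delta_0\}
\]
in the $i$-th chart. Our neighbourhood is
\[
U=\Bigl(V\setminus\bigcup K_i\Bigr)\cup\bigcup P_i .
\]

Let $\mathcal V$ be the space of algebraic divergence-free vector fields on $\C^\ast\times\C^2$. Choose a sequence $v_1,v_2,\dots$ of nonzero multiples of the elements of a basis of $\mathcal V$, in which each basis element occurs infinitely often. Scale them so that $\sum_j\sup|v_j|$ is very small, where the suprema are taken over $\{\frac12\leq|z|\leq4,\ |w|\leq\delta+1\}$. For $s=(s_j)$ in the unit ball of the Banach space $c_0$ of null sequences, the composition of flows
\[
\varphi_s=\exp(s_1v_1)\circ\exp(s_2v_2)\circ\cdots
\]
converges uniformly on a fixed neighbourhood of $\{1\leq|z|\leq3,\ |w|\leq\delta\}$. It preserves $\Omega$, is close to the identity, and is holomorphic in $s$.

Let $\rho(|z|)$ be a smooth function equal to $0$ for $|z|\leq1$ and to $1$ for $|z|\geq2$. The map
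\[
\psi_s=\mathrm{id}+\rho\cdot(\varphi_s-\mathrm{id})\colon P_i\to\C^3
\]
is $C^1$-close to the inclusion of a convex set, so it is an open embedding. On $P_i$, replace the complex structure and the volume form by their pullbacks under $\psi_s$. This changes nothing where $|z|>2$. We do this on all the boxes, with independent parameters. The result is a holomorphic family of Calabi--Yau structures $U_s$ over the unit ball $B$ of a finite product of copies of $c_0$.

The open set $U\setminus\bigcup\{|z|\leq2\}$ of $U_s$ lies in $V$, and each $P_i\subset U_s$ is biholomorphic to an open set of $\C^3$. So none of them contains a compact curve.

A map from a smooth, possibly disconnected, curve is \emph{simple} if it is birational onto its image.

\begin{lemma}\label{lem:ks}
Let $s\in B$ and let $f\colon\Sigma\to U_s$ be simple.
\begin{enumerate}
\item For every effective divisor $D$ on $\Sigma$, the Kodaira--Spencer cocycles of the family span $H^1(\Sigma,f^\ast T_{U_s}(-D))$.
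\item If $f$ is an embedding, they span $H^1(\Sigma,\T/\T^{k+1})$ for every $k\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each box, the part of $f(\Sigma)$ over $\{2<|z|<3\}$ is proper over this annulus, hence finite over it. Choose a thinner annulus $A=\{r_1<|z|<r_2\}$ over which, in every box, $f$ is an embedding, $z\circ f$ is unramified, and $D$ has no points. Let $\Sigma_A\subset\Sigma$ be the part lying over $A$. It is the intersection of the two open sets
\[
f^{-1}\Bigl(\bigcup\{|z|<r_2\}\Bigr),\qquad\Sigma\setminus f^{-1}\Bigl(\bigcup\{|z|\leq r_1\}\Bigr).
\]
These cover $\Sigma$ and have no compact components, so they are Stein.

Let $\mathscr F$ be either sheaf in the statement. It is an iterated extension of vector bundles, by \eqref{eq:graded}. So Mayer--Vietoris gives a continuous surjection
\[
H^0(\Sigma_A,\mathscr F)\to H^1(\Sigma,\mathscr F)
\]
onto a finite dimensional space.

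In the coordinates $(z,w)$, the Kodaira--Spencer cocycle of $\partial/\partial s_j$ is the pullback of $v_j$ under
\[
\exp(s_jv_j)\circ\exp(s_{j+1}v_{j+1})\circ\cdots .
\]
This map tends to the identity as $j\to\infty$, and each basis element occurs infinitely often. Hence the span of the Kodaira--Spencer classes contains the image of $\mathcal V$, in each box separately. It remains to show that these fields are dense in $H^0(\Sigma_A,\mathscr F)$. We may work in one box.

Near a local sheet $w=w(z)$ of $\Sigma_A$, replace $w$ by $w-w(z)$. This preserves $\Omega$, and defines weights and an Euler field $E=x\partial_x+y\partial_y$ near $\Sigma_A$. A section of $\T/\T^{k+1}$ over $\Sigma_A$ is represented by a finite sum $v$ of homogeneous divergence-free fields. The same holds for a section $a\partial_z+b\partial_x+c\partial_y$ of $f^\ast T_{U_s}$, after subtracting $a'(z)x\partial_x$.

The closed $2$-form $\iota_v\Omega$ has only components of positive weight. By Cartan's formula for $E$, it equals $d\theta$ for a holomorphic $1$-form $\theta$ near $\Sigma_A$. Now $\Sigma_A$ is a closed submanifold of the Stein manifold $A\times\C^2$. So $\theta$ agrees to any prescribed order along $\Sigma_A$ with a holomorphic $1$-form on $A\times\C^2$. That form is a locally uniform limit of algebraic $1$-forms $\theta_n$ on $\C^\ast\times\C^2$. The fields $v^{(n)}\in\mathcal V$ defined by $\iota_{v^{(n)}}\Omega=d\theta_n$ then converge to the given section.
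\end{proof}

\subsection{Transversality to all orders}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Consider the following moduli spaces over $B$, where the domain is smooth and its complex structure varies:
\begin{enumerate}
\item[(a)] simple maps $f\colon\Sigma\to U_s$ with $\Sigma$ connected;
\item[(b)] the same, with a point $p$ at which $df$ vanishes;
\item[(c)] simple maps from a curve with one or two components, with two distinct points $p,p'$ such that $f(p)=f(p')$.
\end{enumerate}
Express the conditions at the points in the holomorphic charts of the family. Lemma \ref{lem:ks}(1), with $D=0$, $2p$ and $p+p'$, says that the linearized Cauchy--Riemann operator, with $s$ allowed to vary, is surjective even on variations of $f$ that vanish on $D$. So each space is cut out transversally. As in \cite[Ch.~3]{MS}, it is a second countable Banach manifold, and its projection to $B$ is Fredholm. Since $c_1=0$, the complex indices are $0$, $-2$ and $-1$.

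By the Sard--Smale theorem there is a residual set $R_0\subset B$ of common regular values. For $s\in R_0$ the fibres of (b) and (c) are empty. So the integral curves in $U_s$ are smooth and pairwise disjoint. Regularity in (a) gives $H^1(N_\Sigma)=0$. Then $H^0(N_\Sigma)=0$ as well, because $\chi(N_\Sigma)=0$.

Let $\mathcal E$ be the open subset of (a) formed by the embeddings whose normal bundle has no cohomology. The projection $\mathcal E\to B$ is a local isomorphism. Cover $\mathcal E$ by countably many open sets $S$, each mapping isomorphically to an open subset of $B$. Over $S$ we have a holomorphic family of curves, hence of $k$-jets. Since $\T/\T^0=N_\Sigma$ has no cohomology,
\[
H^1(\Sigma,\T^0/\T^{k+1})\cong H^1(\Sigma,\T/\T^{k+1}).
\]
By Lemmas \ref{lem:stack} and \ref{lem:ks}(2), the classifying map $S\to J_k$ is a submersion at every point. It is so already on a finite dimensional slice through that point.

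So the preimage in $S$ of a proper closed substack of $J_k$ is closed and nowhere dense. The complex points of $J_k$ that do not lie over the generic point are contained in countably many proper closed substacks. We obtain $R$ by removing from $R_0$ all these preimages, for all $S$ and all $k$.
\end{proof}

\section{Triple covers of a general curve}\label{sec:three}

Throughout this section $C\subset Y$ is a very general curve of genus $g$, and $X=\Tot(N)$. Let $\mathcal Y\to\A^1$ be the deformation to the normal cone, with coordinate $t$ on the base. Its fibres are $Y$ for $t\neq0$ and $X$ for $t=0$. The group $\C^\ast$ acts on $\mathcal Y$, with weight $1$ on the fibres of $N$ and weight $-1$ on $\A^1$.

Fix $h$ and $d$. Composing with $\mathcal Y\to Y$ and stabilizing defines a morphism $\M_h(\mathcal Y/\A^1)\to\M_h(Y)$. Let $\mathcal M$ be the preimage of the open substack $\M_h(Y,dC)$. By the proof of Proposition \ref{prop:finite}, the universal map over $\mathcal M$ factors through the preimage of some $C_k$, which is a scheme affine over $C_k$. So $\mathcal M$ is an algebraic Deligne--Mumford stack, with an equivariant perfect obstruction theory of virtual dimension $1$. As a set,
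\[
\mathcal M=\bigl(\M_h(C,d)\times\A^1\bigr)\cup\M_h(X,d).
\]
Let $\mathcal M^+\subset\mathcal M$ be the open substack of maps to $X$ whose image is not contained in the zero section.

\begin{prop}\label{prop:master}
The stack $\mathcal M^+/\C^\ast$ is proper, of virtual dimension $0$, and
\[
G_{h,d}(g)=I_{h,d}(g)+\deg\,[\mathcal M^+/\C^\ast]^{\vir}.
\]
\end{prop}

\begin{proof}
A cycle of degree $d$ in $X$ meets each fibre of $N$ in $d$ vectors $v_1,\dots,v_d$. It has power sums
\[
p_j=v_1^j+\dots+v_d^j\in H^0(C,\Sym^jN).
\]
The map $(p_1,\dots,p_d)$ on $\M_h(X,d)$ is proper, has positive weights, and vanishes exactly on $\M_h(C,d)$. So $\mathcal M^+/\C^\ast$ is a proper Deligne--Mumford stack.

Put $\mathcal M^-=\{t\neq0\}=\M_h(Y,dC)\times\C^\ast$. Complete $\mathcal M$ by adding to each orbit in $\mathcal M^\pm$ its missing point at infinity. In other words, glue in the two line bundles $\mathcal M^\pm\times_{\C^\ast}\A^1$ along the complements of their zero sections. The result is proper, with an equivariant obstruction theory of virtual dimension $1$. So the equivariant integral of $1$ over it vanishes.

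Let $\lambda$ be the equivariant parameter. There are three fixed loci. The first is $\M_h(C,d)$. Its virtual normal bundle is the sum of $R\pi_\ast f^\ast N$, with weight $\lambda$, and a trivial line with weight $-\lambda$. The others are $\mathcal M^-/\C^\ast$ and $\mathcal M^+/\C^\ast$, with normal weights $\lambda$ and $-\lambda$. Virtual localization \cite{GP,CKL} gives
\[
0=-\frac{I_{h,d}(g)}{\lambda}+\frac{G_{h,d}(g)}{\lambda}-\frac{\deg\,[\mathcal M^+/\C^\ast]^{\vir}}{\lambda}.\qedhere
\]
\end{proof}

So we must find the curves in $X$. By \eqref{eq:graded}, a class $\xi\in H^1(C,\Sym^jN^\vee\otimes K_C)$ defines a first order deformation of $X$. The next lemma detects when a curve fails to follow it.

\begin{lemma}\label{lem:pairing}
Let $f\colon\Sigma\to X$ be a nonconstant map from a smooth connected curve. There is a linear form $\ell$ on the obstruction space $H^1(f^\ast T_X)/H^1(T_\Sigma)$ whose value on the obstruction defined by $\xi$ is $j\langle\xi,p_j\rangle$. Here the bracket is Serre duality on $C$.
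\end{lemma}

\begin{proof}
Let $E$ be the Euler field of $X$. The rule $v\mapsto f^\ast(\iota_E\iota_v\Omega)$ defines a map $f^\ast T_X\to K_\Sigma$ that kills $T_\Sigma$. Let $\ell$ be the induced map to $H^1(K_\Sigma)=\C$. For a local section $H$ of $\Sym^jN^\vee\otimes K_C$ we have $\iota_E\iota_{v_H}\Omega=\iota_E\,dH=jH$. The trace of $f^\ast H$ from $\Sigma$ to $C$ is the contraction of $H$ with $p_j$.
\end{proof}

The dimension count in the next proof follows \cite[Lemma~3.1]{BP2}. The cyclic covers that appear are those used there for $g=3$.

\begin{lemma}\label{lem:curves}
Let $g\geq2$, and let $\Gamma\neq C$ be an integral curve in $X$ of degree at most $3$ over $C$. Then $g\geq3$, the degree is $3$, and one of the following holds.
\begin{enumerate}
\item The curve $\Gamma$ is smooth of genus $3g+1$. It is given by $y^3=\sigma$ in a line subbundle $L\subset N$ of degree $1$, where $\sigma\in H^0(L^3)$ has three simple zeros.
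\item We have $g\geq5$, and $\Gamma$ has geometric genus at least $3g+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\colon\Sigma\to X$ be the normalization of $\Gamma$. Since $H^0(N)=0$, we have $p_1=0$.

Let $\mathfrak B$ be the stack of rank two bundles on $C$ with determinant $K_C$. It is smooth of dimension $3g-3$. The pairs $(N,f)$ form countably many stacks of finite type over $\mathfrak B$. Stratify them by smooth stacks and apply generic smoothness. As $N$ is very general, $f$ extends over every first order deformation of $N$. These deformations are the classes in $H^1(\Sym^2N^\vee\otimes K_C)$, so $p_2=0$ by Lemma \ref{lem:pairing}.

In degree at most $2$, the vanishing of $p_1$ and $p_2$ forces $\Gamma=C$. In degree $3$ it gives, with $\omega$ a primitive cube root of unity,
\[
0=v_1^2+v_1v_2+v_2^2=(v_2-\omega v_1)(v_2-\omega^2v_1)
\]
in the symmetric algebra of a fibre of $N$. So $\Gamma$ is invariant under $\mu_3\subset\C^\ast$, and $\Sigma\to C$ is a cyclic triple cover.

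The tautological section of $N$ on $\Sigma$ is an eigenvector for $\mu_3$. It therefore gives a nonzero map $\iota\colon L\to N$, where $L^{-1}$ is a nontrivial eigensheaf in the direct image of $\OO_\Sigma$. We have $L^3\cong\OO_C(A+2A')$, where $A+A'$ is the reduced branch divisor. Put $a=\deg A$, $b=\deg A'$ and $m=\deg L$. Then
\[
3m=a+2b,\qquad g(\Sigma)=3g-2+a+b.
\]

Bundles in $\mathfrak B$ with a subbundle isomorphic to a given line bundle $L$ of degree $m$ form a stack of dimension
\[
-\chi(L^2K_C^{-1})-1=3g-4-2m.
\]
Suppose now that $L$ moves in a family of dimension $r$, and that $\iota$ vanishes on a divisor of degree $\epsilon$. Passing to the saturation, the triples $(N,L,[\iota])$ have dimension at most $3g-4-2m+r-\epsilon$. They can dominate $\mathfrak B$ only if
\begin{equation}\label{eq:dim}
r\geq 2m+1+\epsilon .
\end{equation}
With $r=g$ this gives $2m\leq g-1$. With $r=a+b$ it gives $a\geq b+3$. If $m=1$, then $(a,b)=(3,0)$, $\epsilon=0$ and $g\geq3$, which is case (1). Otherwise $m\geq2$, so $a+b\geq5$ and $g\geq5$, which is case (2).
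\end{proof}

\begin{lemma}\label{lem:count}
Let $g\geq3$. The curves of type (1) form exactly $8\cdot9^{g-3}\binom g3$ orbits under $\C^\ast$, each with stabilizer $\mu_3$. For each such curve $\Gamma$, the spaces $H^0(N_{\Gamma/X})$ and $H^0(N_{\Gamma/\mathcal Y})$ are both the tangent line to the orbit.
\end{lemma}

\begin{proof}
Let $W$ be the variety of pairs $(L,A)\in\Pic^1C\times\Sym^3C$ with $L^3\cong\OO_C(A)$. It is finite and \'etale over $\Sym^3C$. Let $Z$ be the scheme of triples $(L,A,[\iota])$, with $(L,A)\in W$ and $\iota\colon L\to N$ nonzero. By \eqref{eq:dim}, at every point of $Z$ the divisor $A$ is reduced and $\iota$ is a subbundle. So the orbits correspond to the points of $Z$. Scaling by $c$ multiplies $\sigma$ by $c^3$, so the stabilizers are $\mu_3$.

When $N$ varies, the triples with $\iota$ a subbundle form a smooth stack of dimension $3g-3$. By generic smoothness $Z$ is finite and reduced.

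We count it by Porteous' formula. Let $\mathcal L$ be a normalized Poincar\'e bundle, and $\Theta$ the theta class on $\Pic^1C$. The complex $-R\pi_\ast(N\otimes\mathcal L^{-1})$ has Chern character $2+2\Theta$, hence total Chern class $e^{2\Theta}$. The class of $W$ in $\Pic^1C$ is the pullback of $\Theta^{g-3}/(g-3)!$ under $L\mapsto L^3$. So
\[
\#Z=\frac{(2\Theta)^3}{3!}\cdot\frac{(9\Theta)^{g-3}}{(g-3)!}=8\cdot9^{g-3}\binom g3 .
\]

The normal bundle $N_{\Gamma/X}$ is an extension of the pullback of $K_CL^{-1}$ by the pullback of $L^3$. Its direct image on $C$ splits under $\mu_3$ as $V_0\oplus V_1\oplus V_2$. The invariant part is an extension
\[
0\to L^3\to V_0\to K_CL^{-2}\to0,
\]
so $\chi(V_0)=1$. Translations along the fibres identify $V_1$ with $N$. The form $\Omega$ has weight $2$, so Serre duality on $\Gamma$ gives $V_2\cong V_0^\vee\otimes K_C$.

The space $H^0(V_0)$ consists of the invariant first order deformations of $\Gamma$, that is, the deformations of $(L,\sigma,\iota)$. Since $Z$ is reduced, these are tangent to the orbit. So $h^0(V_0)=1$, and $h^0(V_2)=h^1(V_0)=0$. As $H^0(V_1)=H^0(N)=0$, we get $h^0(N_{\Gamma/X})=1$.

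Finally consider
\[
0\to N_{\Gamma/X}\to N_{\Gamma/\mathcal Y}\to\OO_\Gamma\to0 .
\]
We must show that its extension class $\kappa_\Gamma\in H^1(N_{\Gamma/X})$ is nonzero. To first order in $t$, the family $\mathcal Y$ is given by the $1$-jet of $Y$. This is a class $\kappa\in H^1(C,\T^1/\T^2)$, where we identify $\T^1/\T^2$ with the fields of weight one on $X$. The class $\kappa_\Gamma$ is its restriction to $\Gamma$. The linear function $\kappa\mapsto\ell(\kappa_\Gamma)$ is not identically zero, by Lemma \ref{lem:pairing} with $j=3$, because $p_3=3\iota^3(\sigma)\neq0$. There are finitely many orbits and the $1$-jet is generic. So $\kappa_\Gamma\neq0$ for all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
For $g\leq1$ the bundle $N$ is $\OO(-1)^{\oplus2}$, or $L\oplus L^{-1}$ with $L$ of degree $0$ and not torsion. So $C$ is the only curve in $X$. In these cases $\mathcal M^+$ is empty. By Lemma \ref{lem:curves} it is also empty for $d\leq2$ and for $(g,d)=(2,3)$. The first claim now follows from Proposition \ref{prop:master}.

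Let $d=3$ and $g\geq3$, and assume that $h\leq3g+2$ or $g\leq4$. By Lemma \ref{lem:curves}, each point of $\mathcal M^+$ is a stable map $f$ of degree one onto a curve $\Gamma$ of type (1). For such a map $H^0(f^\ast N_{\Gamma/\mathcal Y})=H^0(N_{\Gamma/\mathcal Y})$, which is the tangent line to the orbit.

It follows that every infinitesimal deformation of $f$ factors through a translate of $\Gamma$. Indeed, over a small extension of Artin rings, the failure to factor is a section of $f^\ast N_{\Gamma/\mathcal Y}$, and we remove it by moving along the orbit. Hence $\mathcal M^+/\C^\ast$ is the disjoint union of the stacks $\M_h(\Gamma,1)/\mu_3$, one for each orbit.

On $\M_h(\Gamma,1)$ the induced obstruction theory differs from the usual one by the vector bundle
\[
R^1\pi_\ast f^\ast N_{\Gamma/X}\,\big/\,\OO\cdot\kappa_\Gamma .
\]
Here $\kappa_\Gamma$ vanishes nowhere, because $H^1(N_{\Gamma/X})$ injects into $H^1(f^\ast N_{\Gamma/X})$. Since $\pi_\ast f^\ast N_{\Gamma/X}=\OO$, this bundle has the same class in $K$-theory as $-R\pi_\ast f^\ast N_{\Gamma/X}$. So each orbit contributes $\frac13I_{h,1}(3g+1)$. By \cite{Pan},
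\[
\sum_hI_{h,1}(3g+1)\,u^{2h-2}=\Bigl(2\sin\frac u2\Bigr)^{6g}.
\]
Proposition \ref{prop:master} and Lemma \ref{lem:count} complete the proof.
\end{proof}

In terms of stable pairs, the coefficient of $Q^3$ in $\mathsf P_g$ exceeds the idealized one by
\[
\tfrac83\,q^{-9}(1+q)^{18}\quad\text{for }g=3,\qquad\qquad 96\,q^{-12}(1+q)^{24}\quad\text{for }g=4.
\]
So in genus $4$ the idealized series is integral in degree three, and is still not the contribution of a general curve.

\end{document}
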